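# Mirković–Vilonen cycles and polytopes for affine Kac–Moody groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kamnitzer proved that the MV cycles of a reductive group are the closures of the GGMS strata whose polytopes have MV 2-faces. We extend this theorem to every affine Kac–Moody group, twisted or untwisted. The valuations used in finite type no longer separate the cycles. We supplement them with ideals in a two-dimensional ring, and show that the local colengths of these ideals are the partitions decorating affine MV polytopes.

## 1. Introduction

### 1.1. Previous results

Both sides of Kamnitzer's theorem [Kam] have affine analogues.

*Cycles.* Braverman–Finkelberg–Gaitsgory [BFG] defined MV cycles for Kac–Moody groups. In untwisted affine type they proved that these cycles realize the crystal $B(-\infty)$ of the dual algebra. Bouthier–Vasserot [BV] proved finiteness and dimension results in symmetrizable types, and a geometric Satake equivalence in affine types.

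*Polytopes.* Affine MV polytopes, which are decorated with partitions, were constructed from preprojective algebras [BKT], combinatorially in rank two [BDKT], from KLR algebras [TW], and from PBW bases [MT1, MT2]. They are characterized by their 2-faces [TW, Theorem B].

Relating the two sides is posed as an open problem in the introductions of [Mu] and [MT1]. Muthiah [Mu] separated the cycles of $\widehat{SL}_n$ by valuations on Fock space. He also observed that Kamnitzer's valuations miss the imaginary data, already for $\widehat{SL}_2$. Bozec–Gaussent [BoG] obtained the undecorated polytopes from paths in masures, and gave a method for reading the partitions for $\widehat{\mathfrak{sl}}_2$. Hong–Shen–Weng [HSW] treat twisted affine Grassmannians, where the relevant root system is still finite.

We solve the problem in all affine types.

### 1.2. Definitions

Let $\dot G$ be a pinned, simple, simply connected complex group. Denote its torus by $\dot T$, its maximal unipotent subgroup by $N$, its Weyl group by $\dot W$, its simple roots by $\dot\alpha_i$, its fundamental weights by $\omega_i$, and its dual Coxeter number by $h$. Normalize the invariant form so that short coroots have square $2$, and put $d_i=(\dot\alpha_i^\vee,\dot\alpha_i^\vee)/2$.

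Let $\sigma$ be a pinned automorphism of order $r\in\{1,2,3\}$ and $\zeta$ a primitive $r$th root of unity. Let $\sigma$ act on loops by $(\sigma g)(z)=\sigma(g(\zeta^{-1}z))$. Every derived affine Kac–Moody algebra has the form
$$\mathfrak g=(\dot{\mathfrak g}[z^{\pm1}]\oplus\mathbb Cc)^\sigma$$
[Kac, Chapters 7–8]. Its simple roots $\alpha_j$ are $\alpha_0$ and one root for each $\sigma$-orbit $j$ of nodes. Its minimal imaginary coroot is $rc$, which has height $h$. Write $W$ for its Weyl group and $\Lambda_j$ for its fundamental weights. A bar denotes the finite part of a root, coweight or Weyl group element.

Put $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$. Let $G$ be the minimal simply connected Kac–Moody group of $\mathfrak g$ over $\mathcal K$, with its homomorphism $g\mapsto\dot g$ to $\dot G(\mathcal K[z^{\pm1}])^\sigma$. Let $G_{\mathcal O}$ be the stabilizer of the lattices $V\otimes\mathcal O$, where $V$ runs over the integrable highest weight modules, the integrable lowest weight modules and the loop modules $\dot V[z^{\pm1}]$.

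Put $\mathrm{Gr}=G_{\mathcal O}\backslash G$. For $L=[g]$, and an extremal vector $v_\gamma$ of weight $\gamma=\pm w\Lambda_j$, put
$$D_\gamma(L)=\operatorname{val}(gv_\gamma).$$
For $\mu$ in the coroot lattice, let
$$X(\mu)=\{L: D_{\Lambda_j}(L)=0,\ D_{-\Lambda_j}(L)=-\langle\Lambda_j,\mu\rangle\text{ for all }j\}.$$
This is the variety studied in [BFG]; see §2.2. Its irreducible components are the **MV cycles**.

Here is the new invariant. Let $\gamma=w\omega_i$ with $w\in\dot W^\sigma$. The coordinates of $\dot gv_\gamma$ generate a fractional ideal $t^kI_\gamma(L)$, where
$$I_\gamma(L)\subset\mathcal O[z^{\pm1}]$$
is not contained in $(t)$. This ideal contains a power of $t$ because $\dot g$ is invertible, so it has finite colength. Let $\mathcal Z_\gamma(L)$ be the divisor on $\mathbb C^\times$ whose multiplicity at $p$ is the colength of $I_\gamma(L)$ at $(t,z)=(0,p)$.

Call $L$ **regular at $w$** if the divisors $\mathcal Z_{w\omega_i}(L)$ have pairwise disjoint supports. Call it **regular** if this holds for all $w\in\dot W^\sigma$. If $L$ is regular at $w$ and $\gamma=w\omega_i$, let $\lambda_\gamma(L)$ be the partition formed by the multiplicities of $\mathcal Z_\gamma(L)$, taking one for each $\langle\zeta\rangle$-orbit that meets its support. This is well defined, and $\lambda_{\sigma\gamma}=\lambda_\gamma$, because $\mathcal Z_{\sigma\gamma}=\zeta\mathcal Z_\gamma$.

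For example, $\dot g=\left(\begin{smallmatrix}z-p&-t^{-m}\\ t^m&0\end{smallmatrix}\right)$ has $\lambda_\omega=(m)$ and $\lambda_{-\omega}=\varnothing$.

A **decorated pseudo-Weyl polytope** $P$ is a polytope with vertices in the coroot lattice and edges parallel to coroots, together with partitions $\pi^\gamma=\pi^{\sigma\gamma}$ for $\gamma=w\omega_i$, $w\in\dot W^\sigma$. The face on which all the $w\omega_i$ are minimal is the *vertical edge of type $w$*. It is required to have edge vector
$$\sum_{i\bmod\sigma}d_i\,|\pi^{w\omega_i}|\,rc .$$
By [TW, Theorem B], $P$ is an **affine MV polytope** for $\mathfrak g^\vee$ exactly when:

- each 2-face of finite type satisfies the tropical Plücker relations;
- each 2-face of affine type, after removing the vertical segment contributed by the partitions common to its two vertical edges, is a rank two MV polygon of [BDKT].

Define the **GGMS stratum**
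$$A(P)=\{L\text{ regular}:\ D_\gamma(L)=\min\nolimits_P\gamma\ \ (\gamma=\pm w\Lambda_j),\quad \lambda_\gamma(L)=\pi^\gamma\ \ (\gamma=w\omega_i)\}.$$

### 1.3. The result

**Main Theorem.** *Let $\mathfrak g$ be any affine Kac–Moody algebra.*

1. *Let $P$ be a decorated pseudo-Weyl polytope with lowest vertex $0$ and highest vertex $\mu$. The closure of $A(P)$ in $X(\mu)$ is an MV cycle if and only if $P$ is an affine MV polytope. Every MV cycle arises from exactly one $P$, and $A(P)$ contains a dense open subset of it.*
2. *For every path and every Lusztig datum of weight $\mu$ (§6), the corresponding Lusztig stratum is irreducible and constructible of dimension $\operatorname{ht}\mu$. For a fixed path, the closures of these strata are the MV cycles, each occurring once.*
3. *The bijection in (1) respects both crystal structures. For $L\in A(P)$, the polytope $P$ is, up to translation, the Newton polytope of the rational curve $z\mapsto[\dot g(z)]$ in the affine Grassmannian of $\dot G$.*

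If $r=1$ and $\mu$ does not involve $\alpha_0^\vee$, the curves are constant and the ideals are trivial. Part (1) is then Kamnitzer's theorem. We make no claim for indefinite types.

Several ideas are borrowed. Section 5 adapts [BFG], using the formula for crystal operators from [BaG, Mu], and its conclusion was known in untwisted type. The reduction to purely imaginary data follows [MT1, MT2]. The use of rational curves goes back to Atiyah [At]. The use of colengths was suggested by Hilbert schemes of points supported on a curve [Na].

## 2. The varieties $X(\mu)$

### 2.1. Vertices and edges

Let $R_+$ be the set of positive real roots. A *positive system* is a set $\mathfrak b=\pm wR_+$; we abbreviate $\pm R_+$ to $\pm$. Let $U_{\mathfrak b}$ be generated by the root groups $x_\beta(\mathcal K)$ with $\beta\in\mathfrak b$.

By the Iwasawa decomposition, $L=[t^{\mu_{\mathfrak b}}u]$ with $u\in U_{\mathfrak b}$. The component of $uv_\gamma$ along $v_\gamma$ is $v_\gamma$, so
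$$D_\gamma(L)\le\langle\gamma,\mu_{\mathfrak b}\rangle ,$$
with equality when $\gamma$ is a fundamental weight of $\mathfrak b$. Thus $\mu_{\mathfrak b}=\mu_{\mathfrak b}(L)$ is unique, and $\mu_+\le\mu_{\mathfrak b}\le\mu_-$. The convex hull $P(L)$ of these finitely many points satisfies $D_\gamma(L)=\min_{P(L)}\gamma$.

Right multiplication acts on these data as follows.

- The element $t^\nu$ translates the vertices and fixes the ideals.
- A lift $\tilde w$ of $w\in W$ gives $\mu_{\mathfrak b}(L\tilde w)=w^{-1}\mu_{w\mathfrak b}(L)$ and $I_\gamma(L\tilde w)=I_{\bar w\gamma}(L)$.
- The element $x_\beta(q)$ fixes $\mu_{\mathfrak b}$ if $\beta\in\mathfrak b$. It fixes $I_{w\omega_i}$ if $w^{-1}\bar\beta>0$.

Let $\beta$ be a simple root of $\mathfrak b$. Write $L=[x_\beta(\theta)t^{\mu_{\mathfrak b}}u]$ with $u\in U_{\mathfrak b}\cap U_{s_\beta\mathfrak b}$. Let $v$ be an extremal vector for the fundamental weight of $\mathfrak b$ dual to $\beta^\vee$. Let $v'$ be its reflection, normalized by $x_\beta(q)v'=v'+qv$. If $f$ is a coordinate at which $gv$ attains its valuation, then
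$$\theta\equiv t^{\langle\beta,\mu_{\mathfrak b}\rangle}f(gv')/f(gv)\pmod{\mathcal O}.\tag{1}$$
Hence $\theta=\theta_{\mathfrak b,\beta}(L)\in\mathcal K/\mathcal O$ is well defined. Write $\operatorname{pol}\theta\ge0$ for its pole order. The $SL_2$ identity
$$x(q)=y(q^{-1})\begin{pmatrix}0&q\\-q^{-1}&0\end{pmatrix}y(q^{-1})\tag{2}$$
gives the first formula below, and the second is immediate:
$$\mu_{s_\beta\mathfrak b}-\mu_{\mathfrak b}=(\operatorname{pol}\theta)\beta^\vee,\qquad \theta(Lx_\beta(q))=\theta(L)+t^{\langle\beta,\mu_{\mathfrak b}\rangle}q.\tag{3}$$

### 2.2. Algebraic structure

Let $\hat U$ be the pro-unipotent completion of the positive unipotent group. For a possibly non-unital algebra $A$, the $A$-points of a (pro-)unipotent group are defined by exponentiating its Lie algebra with coefficients in $A$.

For $L=[u]$ with $u\in U_+$, write uniquely
$$u\in\hat U(\mathcal O)\,n(L),\qquad n(L)\in\hat U(t^{-1}\mathbb C[t^{-1}]).$$
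The coordinates of the vectors $nv_{-\Lambda_j}$ generate $\mathbb C[\hat U]$, so $U_+\cap G_{\mathcal O}=U_+\cap\hat U(\mathcal O)$. Thus $n(L)$ is well defined and determines $L$.

Let $\mathcal F^\mu$ be the set of $n\in\hat U(t^{-1}\mathbb C[t^{-1}])$ with $\operatorname{val}(nv_{-\Lambda_j})=-\langle\Lambda_j,\mu\rangle$ for all $j$. Let $o$ be the base point of Kashiwara's flag scheme. Via $t\mapsto n(t)o$, the set $\mathcal F^\mu$ is the variety of based maps of degree $\mu$ that leave the big cell only at $t=0$. We use the following result of [BFG, §2 and Appendix].

> **(Z)** The variety $\mathcal F^\mu$ is of finite type, and each of its components has dimension at least $\operatorname{ht}\mu$.

The next lemma is essentially known [BFK, BV].

**Lemma 1.** *The map $L\mapsto n(L)$ is a bijection $X(\mu)\to\mathcal F^\mu$.*

*Proof.* Only surjectivity remains. Let $n\in\mathcal F^\mu$. The translates of the big cell cover the flag scheme, so $no=\tilde wko$ for some $w\in W$ and $k\in\hat U(\mathcal O)$. Factor $k=k'k''$, where $\tilde wk'\tilde w^{-1}\in\hat U(\mathcal O)$ and $k''$ is a finite product of real root elements. Then $n'=(\tilde wk'\tilde w^{-1})^{-1}n$ satisfies $n'o\in Go$. This point lies in the big cell, so the Birkhoff decomposition of $G$ gives $n'\in U_+$. Take $L=[n']$. ∎

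We give $X(\mu)$ this reduced variety structure. A map to $X(\mu)$ from a variety is a morphism exactly when the coordinates of $n(L)$ are regular functions.

We may compute $D_\gamma$ and (1) with $n(L)$ in place of $g$. Hence the conditions $D_\gamma\ge M$ are closed, and $\theta_{\mathfrak b,\beta}$ is a regular function wherever $\mu_{\mathfrak b}$ is constant.

**Lemma 2.** *Let $L:Y\to X(\mu)$ be a morphism from an affine variety, and let $g\in SL_2(\mathbb C[Y]((t)))$ act through a simple root $\alpha$. If $\mu_\pm(Lg)$ are constant, then $Lg$, translated so that $\mu_+=0$, is a morphism.*

*Proof.* Write $n(L)=x_\alpha(\theta)n'$, with $n'$ in the pro-unipotent radical $\hat U'$ of the minimal parabolic. The first column of $x_\alpha(\theta)g$ has constant valuation. So, locally on $Y$,
$$x_\alpha(\theta)g=k\,x_\alpha(\theta')t^\nu,\qquad k\in SL_2(\mathbb C[Y][[t]]).$$
Since $SL_2(\mathcal O)$ normalizes $\hat U'(\mathcal O)$, the element $n(Lgt^{-\nu})$ is the normal form of $x_\alpha(\theta')t^\nu g^{-1}n'gt^{-\nu}$. Its coordinates are regular. ∎

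### 2.3. Simple roots

Fix a simple root $\alpha=\alpha_j$ and omit the index $j$. Put $x=x_\alpha$ and $y=x_{-\alpha}$. Define $\varphi$ and $\varphi^*$ by
$$\mu_--\mu_{-sR_+}=\varphi\,\alpha^\vee,\qquad \mu_{sR_+}-\mu_+=\varphi^*\alpha^\vee,$$
and set
$$\epsilon=\varphi-\langle\alpha,\mu_-\rangle,\qquad\epsilon^*=\varphi^*+\langle\alpha,\mu_+\rangle,\qquad J=\epsilon+\epsilon^*.$$
Then
$$(\mu_--\mu_+)(L\tilde s)=(\mu_--\mu_+)(L)+J(L)\alpha^\vee.\tag{4}$$
Let $E_a\subset t^{-1}\mathbb C[t^{-1}]$ be the set of elements of pole order $a$. It is irreducible of dimension $a$.

**Lemma 3.** *There are isomorphisms*
$$X(\mu)_{\varphi=0}\times E_a\to X(\mu+a\alpha^\vee)_{\varphi=a},\qquad (L,q)\mapsto Lx(t^{-\langle\alpha,\mu\rangle}q),$$
$$X(\mu)_{\varphi^*=0}\times E_a\to X(\mu+a\alpha^\vee)_{\varphi^*=a},\qquad (L,q)\mapsto Ly(q)t^{a\alpha^\vee}.$$

*Proof.* Apply (3) to $(\mathfrak b,\beta)=(-sR_+,\alpha)$ and to $(sR_+,-\alpha)$. In each case $q$ is recovered from $\theta_{\mathfrak b,\beta}$. The maps and their inverses are morphisms by (1) and Lemma 2. ∎

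**Lemma 4.** *Let $\operatorname{val}q=\epsilon(L)-k$ with $k\ge1$, and put $L'=Lx(q)$. Then $\varphi(L')=\varphi(L)+k$, and:*

- *if $k>J(L)$, then $\varphi^*(L')=\varphi^*(L)+k-J(L)$ and $J(L')=0$;*
- *if $k\le J(L)$ and $q$ is general, then $\varphi^*(L')=\varphi^*(L)$.*

*The same holds with $x,\epsilon,\varphi$ and $y,\epsilon^*,\varphi^*$ interchanged.*

*Proof.* By (3), $\theta_{-sR_+,\alpha}$ changes by a term of valuation $-\varphi-k$, and $\theta_{+,\alpha}$ by a term of valuation $J-k-\varphi^*$. The other case is symmetric. ∎

## 3. A local length computation

Fix $p\in\mathbb C^\times$ and put $u=z-p$. We use the rings
$$R=\mathbb C[[u,t]],\qquad\mathbb A=\mathbb C((u))[[t]],\qquad\mathbb F=\mathbb A[1/t],$$
$$S=t^{-1}\mathbb C[[u]][t^{-1}],\qquad Q=t^{-1}u^{-1}\mathbb C[t^{-1},u^{-1}].$$
They satisfy $R[1/t]=R\oplus S$, $\ \mathbb F=\mathbb A\oplus Q\oplus S$ and $\mathbb A\cap R[1/t]=R$.

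For a finite-dimensional $\dot G$-module $V$ and $g\in\dot G(R[1/t])\cap\dot G(\mathbb A)N(\mathbb F)$, put
$$\ell_V(g)=\dim_{\mathbb C}V_{R[1/t]}\big/(g^{-1}V_R+V_S).$$

**Lemma 5.**

1. *$\ell_V(g)$ depends only on the double coset $\dot G(R)\,g\,N(R[1/t])$.*
2. *Let $\dot G=SL_2$, and let the first column of $g$ generate an ideal $I$ of colength $m$. Then $\ell_V(g)=\frac m2\sum_\chi\langle\chi,\dot\alpha^\vee\rangle^2$, summed over the weights of $V$ with multiplicity.*
3. *Suppose the coordinates of $gv_{\omega_k}$ generate $R$ for all $k\ne i$. Then $g\in\dot G(R)\,g_0\,N(R[1/t])$, with $g_0$ in the $i$th copy of $SL_2(R[1/t])$.*

*Proof.* (1) Choose a Borel-stable complete flag in $V$. The graded pieces of $g^{-1}V_R$ are ideals $\mathfrak a_l\subset\mathbb A\cap R[1/t]=R$. Since $\mathfrak a_l\cap S=0$, the graded pieces of $g^{-1}V_R+V_S$ are $\mathfrak a_l\oplus S$. Therefore
$$\ell_V(g)=\sum_l\dim R/\mathfrak a_l.$$
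The ideals $\mathfrak a_l$ depend only on the double coset.

(2) We may take $V=\operatorname{Sym}^k\mathbb C^2$. Let $v=(f_1,f_2)$ be the first column of $g$. Its entries are coprime. By Gauss's lemma, an element of $\operatorname{Sym}^kR^2$ divisible by $v^{k-l}$ over $R[1/t]$ has the form $v^{k-l}F$ with $F\in\operatorname{Sym}^lR^2$. Its graded value is $F(-f_2,f_1)$, so $\mathfrak a_l=I^l$.

As $I$ is a complete intersection, $I^l$ has colength $m\binom{l+1}2$. The sum over $0\le l\le k$ is $m\binom{k+2}3$, which is the stated value.

(3) The lines spanned by the $gv_{\omega_k}$, $k\ne i$, define an $R$-point of the corresponding partial flag variety. It lifts to $\dot G(R)$, because $R$ is local. After left multiplication by an element of $\dot G(R)$, therefore, $g$ fixes all these $v_{\omega_k}$. Their common stabilizer is the product of the $i$th $SL_2$ and the unipotent radical of the $i$th minimal parabolic. ∎

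We will also use the identity
$$\sum_{\dot\alpha}\langle\dot\alpha,\nu\rangle\dot\alpha=2h(\nu,\cdot),\tag{5}$$
where the sum is over all roots of $\dot G$.

## 4. Rational curves

The ordinary affine Grassmannian $\dot{\mathrm{Gr}}$ of $\dot G$ is ind-projective. Hence $L=[g]$ defines a $\sigma$-equivariant curve
$$\phi_L:\mathbb P^1\to\dot{\mathrm{Gr}},\qquad z\mapsto[\dot g(z)].$$
For $w\in\dot W$ put $S_w^\nu=[t^\nu]\,wN(\mathcal K)w^{-1}$. Evaluating $U_+$ at $z=0$ and $U_-$ at $z=\infty$ gives
$$\phi_L(0)\in S_e^{\bar\mu_+},\qquad\phi_L(\infty)\in S_{w_0}^{\bar\mu_-}.\tag{6}$$
If $\mu_+=0$, then $n(L)$ is a formal arc in the big cell $\ker(\dot G(\mathbb C[t^{-1}])\to\dot G)$. By its definition, it is the Taylor expansion of $\phi_L$ at $0$. In particular $\phi_L$ determines $L$.

Represent $[k]\in\dot{\mathrm{Gr}}$ by the lattice $\operatorname{Ad}(k^{-1})\dot{\mathfrak g}[[t]]$, and take its Plücker vector in a sufficiently large truncation $t^{-M}\dot{\mathfrak g}[[t]]/t^M\dot{\mathfrak g}[[t]]$. Identify weights with coweights by the invariant form.

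By (5), the Plücker vector of $[t^\nu]$ has weight $2h\nu$. The Plücker vector of a point of $S_w^\nu$ is a nonzero multiple of it, plus terms whose weights are higher in the order defined by $w$.

Represent $\phi_L$ by a Laurent polynomial vector $\sum\Phi_{\chi,k}z^k$ with no zero on $\mathbb C^\times$, where $\Phi_{\chi,k}$ has weight $\chi$. Its **Newton polytope** is
$$\operatorname{conv}\{(\chi^\sigma+kc)/2h:\Phi_{\chi,k}\ne0\},$$
where $\chi^\sigma$ is the $\sigma$-average of $\chi$.

For $w\in\dot W$, define $\nu_w$ by requiring that the generic point of the curve lie in $S_w^{\nu_w}$. Let $\Delta_w(z)$ be the Plücker coordinate at $[t^{\nu_w}]$, and put
$$\mathcal D_w=\tfrac1{2h}\operatorname{div}(\Delta_w)|_{\mathbb C^\times}.$$

**Lemma 6.**

1. *For $w\in\dot W^\sigma$, the divisor $\mathcal D_w$ is unchanged by $L\mapsto Lx_\beta(q)$ if $w^{-1}\bar\beta>0$.*
2. *If $L$ is regular at $w$, then $\mathcal D_w=\sum_id_i\mathcal Z_{w\omega_i}$.*
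3. *Let $w\in\dot W$ and $\nu_{w\dot s_i}-\nu_w=m\,w\dot\alpha_i^\vee$ with $m>0$. Then all multiplicities of $\mathcal D_{w\dot s_i}-\mathcal D_w$ lie in $d_im\mathbb Z$.*

*Proof.* After multiplying the curve by a Weyl representative and some $t^\nu$, we may assume $w=e$ and $\nu_e=0$.

Take $V=\dot{\mathfrak g}$. Near $p$, the function $\Delta_e$ is the determinant of the projection
$$\dot g^{-1}V_R/t^MV_R\to V_R/t^MV_R$$
along $V_S$. Its order is the length of the cokernel, namely $\ell_V(\dot g)$. Statements (1) and (2) now follow from Lemma 5 and (5).

For (3), write the generic point as $[\dot x_i(\xi)n']$. Here $\xi$ has pole order $m$, and $n'$ lies in the unipotent radical of the $i$th minimal parabolic. A cocharacter orthogonal to $\dot\alpha_i$ contracts $n'$ to $1$ without changing $\Delta_{\dot s_i}/\Delta_e$.

This ratio is therefore given by a nowhere vanishing regular function of $\xi\in E_m\cong\mathbb C^\times\times\mathbb C^{m-1}$. Such a function is a constant times a power of the leading coefficient of $\xi$. Comparing $\dot T$-weights shows that the exponent is $2hd_im$. The leading coefficient is a rational function of $z$, and (3) follows. ∎

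**Proposition 7.** *The Newton polytope of $\phi_L$ is a translate of $P(L)$ by a multiple of $c$. For $w\in\dot W^\sigma$, the lower and upper ends $\mu_w^+,\mu_w^-$ of the vertical edge of type $w$ satisfy*
$$\bar\mu_w^\pm=\nu_w,\qquad\mu_w^--\mu_w^+=(\deg\mathcal D_w)\,c.$$
*In particular, if $L$ is regular at $w$, then*
$$\mu_w^--\mu_w^+=\sum_{i\bmod\sigma}d_i|\lambda_{w\omega_i}(L)|\,rc.\tag{7}$$

*Proof.* For a $\sigma$-invariant real coweight $\eta$, put $f_\eta(\nu+kc)=(\nu,\eta)+k$. If $\eta$ lies on no wall, then
$$\mathfrak b(\eta)=\{\bar\beta+k\delta:\langle\bar\beta,\eta\rangle+k>0\}$$
is a positive system for which $f_\eta$ is dominant. So on $P(L)$, the function $f_\eta$ is minimal at $\mu_{\mathfrak b(\eta)}$ and maximal at $\mu_{-\mathfrak b(\eta)}$.

Let $\eta$ be rational, and pass to a root of $z$ if necessary. For $g\in U_{\mathfrak b(\eta)}$ we have $z^\eta\dot gz^{-\eta}\to1$ as $z\to0$. Hence
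$$\lim_{z\to0}\phi_L(z)z^{-\eta}=[t^{\bar\mu_{\mathfrak b(\eta)}}].$$
Right multiplication by $z^{-\eta}$ multiplies $\Phi_{\chi,k}$ by $z^{(\chi,\eta)}$. Thus the monomials minimizing $f_\eta$ have $\chi=2h\bar\mu_{\mathfrak b(\eta)}$.

The minima of $f_\eta$ on the two polytopes are therefore continuous piecewise linear functions of $\eta$ with equal gradients. They differ by a constant. The same argument at $z=\infty$ applies to the maxima.

Take $\eta$ deep in the chamber $w$. Then $\mu_w^+=\mu_{\mathfrak b(\eta)}$ and $\mu_w^-=\mu_{-\mathfrak b(-\eta)}$, and the corresponding monomials are the first and last terms of $\Delta_w$. We obtain $\bar\mu_w^\pm=\nu_w$ and
$$\mu_w^--\mu_w^+=(\deg\mathcal D_w+\kappa(L))c,$$
where $\kappa(L)$ is the difference of the two constants. It does not depend on $w$.

Given a real root $\beta$, choose $w$ with $w^{-1}\bar\beta>0$. Then $x_\beta(q)$ preserves both $\mu_w^\pm$ and $\mathcal D_w$, so it preserves $\kappa$. The root groups generate $G$, and $\kappa([1])=0$. Hence $\kappa=0$, and the two polytopes are translates. Formula (7) follows from Lemma 6(2). ∎

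**Corollary 8.** *If $\mu_{wR_+}(L)=0$ for all $w\in W$, then $L=[1]$.*

*Proof.* We have $\nu_e=\nu_{w_0}=0$. Since $S_e^0\cap S_{w_0}^0=\{[1]\}$, the curve is constant at $[1]$, and $n(L)=1$. ∎

## 5. Dimension and crystal structure

We use the following feature of affine type. A positive combination of all the $\alpha_j$ vanishes on the coroot lattice, so
$$\langle\alpha_j,\mu\rangle\le0\text{ for all }j\quad\Longrightarrow\quad\langle\alpha_j,\mu\rangle=0\text{ for all }j.\tag{8}$$
"Generic" will mean generic over a countable algebraically closed field of definition. A generic series has algebraically independent coefficients, and successive generic choices are independent.

**Proposition 9.** *Every component of $X(\mu)$ has dimension $\operatorname{ht}\mu$.*

*Proof.* By (Z), only the upper bound is needed. Suppose that $Y\subset X(\mu)$ is irreducible and locally closed, that $\dim Y>\operatorname{ht}\mu$, and that $\operatorname{ht}\mu$ is minimal. Shrink $Y$ so that all $\varphi_j,\varphi_j^*$ are constant. They must vanish, since otherwise Lemma 3 gives a smaller counterexample.

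By Lemma 2, $Y\tilde s_j\subset X(s_j\mu)$ has the same dimension as $Y$. Minimality gives $\langle\alpha_j,\mu\rangle\le0$ for all $j$, so $s_j\mu=\mu$ by (8). Thus each $Y\tilde s_j$ is again a minimal counterexample.

Iterating, a generic $L\in Y$ has $\varphi_j^*(L\tilde w)=0$ for all $j$ and $w$. By Corollary 8, $L=[1]$. This contradicts $\dim Y>0$. ∎

Let $\mathcal B$ be the set of all MV cycles. We work up to translation, and evaluate $\varphi_j,\varphi_j^*,J_j$ at generic points.

By Lemma 3 and Proposition 9, a cycle with $\varphi_j=a$ is the closure of $Z_0\times E_a$. Here $Z_0$ is a component of dimension $\operatorname{ht}\mu$ of some $X(\mu)_{\varphi_j=0}$. Replacing $a$ by $a\pm1$ defines operators $e_j,f_j$. The second isomorphism of Lemma 3 defines $e_j^*,f_j^*$ in the same way.

For generic $L\in Z$, formula (3) gives two facts.

- **(G1)** If $q\in t^{\epsilon_j-1}\mathcal O$ is generic, then $Lx_j(q)$ is generic in $e_jZ$. The same holds for $y_j,\epsilon_j^*,e_j^*$.
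- **(G2)** Every element of the group $H_j$ generated by $x_j(t^{\epsilon_j}\mathcal O)$ and $y_j(t^{\epsilon_j^*}\mathcal O)$ acts birationally on $Z$. Indeed, each generator translates the coordinate in $E_a$.

If $J_j=0$, then $H_j$ contains a translate of $\tilde s_j$. Therefore
$$J_j(Z)=0\quad\Longrightarrow\quad\tilde s_j\text{ acts birationally on }Z,\text{ up to translation}.\tag{9}$$

**Proposition 10.** *With these two structures, $\mathcal B$ is the bicrystal $B(-\infty)$ of $\mathfrak g^\vee$.*

*Proof.* We use the Kashiwara–Saito criterion [KS] in the form [TW, Proposition 1.4]. It requires that $e_j,e_j^*$ be everywhere defined, that both crystals be generated by a common lowest element of weight zero, and that the following hold:

- (a) $e_j^*e_k=e_ke_j^*$ for $j\ne k$;
- (b) $J_j\ge0$;
- (c) if $J_j=0$, then $e_j=e_j^*$;
- (d) if $J_j\ge1$, then $e_j$ preserves $\varphi_j^*$ and $e_j^*$ preserves $\varphi_j$;
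- (e) if $J_j\ge2$, then $e_je_j^*=e_j^*e_j$.

For (a), the group $x_k$ commutes with $y_j$ and preserves $\epsilon_j^*$, while $y_j$ preserves $\epsilon_k$. Now apply (G1). Condition (b) follows from (4) and Proposition 9, since multiplication by $\tilde s_j$ preserves dimension. Condition (d) is Lemma 4.

For (c), let $q\in t^{\epsilon-1}\mathcal O$ be generic. By (2),
$$x(q)=k\,y(t^{-2}q^{-1})\,t^{\alpha^\vee},\qquad k=y(q^{-1})\begin{pmatrix}0&tq\\-(tq)^{-1}&0\end{pmatrix}\in H_j.$$
By (G2), $Lk$ is generic in $Z$ and independent of $q$. The series $t^{-2}q^{-1}$ is generic in $t^{\epsilon^*-1}\mathcal O$. So (G1) gives (c).

For (e), take generic $q\in t^{\epsilon-1}\mathcal O$ and $q'\in t^{\epsilon^*-1}\mathcal O$. Then $a=1+qq'$ is a unit of $\mathcal O$, and
$$x(q)y(q')=a^{\alpha^\vee}y(aq')x(q/a).$$
The connected group $\mathcal O^\times$ acts algebraically through $\alpha^\vee$ and preserves $Z$. The substitution $(q,q')\mapsto(q/a,aq')$ is invertible, since it preserves $qq'$. So (G1) gives (e).

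It remains to check generation. Suppose that all $\varphi_j,\varphi_j^*$ vanish on $Z$. By (b) and (8), all $J_j$ vanish. By (9) and Corollary 8, $Z=\{[1]\}$.

Next suppose that $Z\ne\{[1]\}$ has all $\varphi_k=0$, and has minimal height with this property. Then some $\varphi_j^*(Z)$ is positive. The operator $e_j^*$ does not decrease any $\varphi_k$, by §2.1 and Lemma 4. Minimality forces $f_j^*Z=\{[1]\}$. But then $\varphi_j(Z)=1$ by Lemma 4, a contradiction. The starred structure is treated symmetrically. ∎

Write $Z_b$ for the cycle corresponding to $b\in B(-\infty)$.

## 6. Lusztig strata

### 6.1. Paths and moves

A **path of type $w\in\dot W^\sigma$** consists of two infinite reduced galleries of positive systems,
$$+=\mathfrak b_0,\mathfrak b_1,\dots\qquad\text{and}\qquad-=\mathfrak b^0,\mathfrak b^1,\dots$$
The first crosses the walls of all $\beta\in R_+$ with $w^{-1}\bar\beta<0$, in an order $\beta_1,\beta_2,\dots$, and no others. The second crosses exactly the remaining walls, in an order $\beta^1,\beta^2,\dots$. The path defines the convex order
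$$\beta_1\prec\beta_2\prec\dots\prec\delta\prec\dots\prec\beta^2\prec\beta^1,$$
and the corresponding order on coroots.

General lines through the fundamental alcove give paths. So every positive system lies on a path. Moreover, if $w^{-1}\bar\alpha_j<0$, some path of type $w$ begins with $\alpha_j$.

If $\beta_1=\alpha_j$, the *rotated* path is $s_j\beta_2\prec\dots\prec s_j\beta^1\prec\alpha_j$. It has type $\bar s_jw$.

A **Lusztig datum** $\mathbf a$ consists of integers $a_k,a^k\ge0$, almost all zero, and partitions $\lambda^i=\lambda^{\sigma i}$. Its weight is
$$\operatorname{wt}\mathbf a=\sum_k a_k\beta_k^\vee+\sum_k a^k(\beta^k)^\vee+\sum_{i\bmod\sigma}d_i|\lambda^i|\,rc.$$
It is *purely imaginary* if all $a_k,a^k$ vanish.

The **Lusztig stratum** $A^\prec(\mathbf a)$ consists of the $L$ with $\mu_+=0$ that are regular at $w$, have edge lengths $a_k,a^k$ along the path, and satisfy $\lambda_{w\omega_i}(L)=\lambda^i$. By (7), it is contained in $X(\operatorname{wt}\mathbf a)$.

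We use three *moves* on pairs $(\prec,\mathbf a)$. None changes the partitions.

1. Change $a_1$ or $a^1$.
2. If $a_1=0$, rotate the path and move this zero to the last position; or do the inverse.
3. If $\mathbf a$ is purely imaginary, replace the path by another of the same type.

Move 3 does not change the stratum, since the real entries vanish exactly when $\mu_w^\pm=\mu_\pm$.

Moves 1 and 2 erase all real entries in finitely many steps. Moves 3 and 2 then decrease the length of $w$ in $\dot W^\sigma$. Hence *every pair reduces to a purely imaginary datum of type $e$.*

### 6.2. Purely imaginary points

Let $\mathcal N$ be the set of $\sigma$-equivariant $n(z)\in N(t^{-1}\mathbb C(z)[t^{-1}])$ that are regular at $0$ and satisfy $n(\infty)=1$.

**Lemma 11.** *The rule $\phi_L=[n]$ identifies $\mathcal N$ with the set of $L$ that have $\mu_+=0$ and vanishing real entries along a path of type $e$.*

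*Proof.* The finite parts of the $\beta_k$ are all negative, and those of the $\beta^k$ are all positive. So the real entries vanish exactly when $\bar\mu_+=\nu_e=\bar\mu_-$.

By (6), this says that the generic point and $\phi_L(0)$ lie in $S_e^0$, and that $\phi_L(\infty)\in\overline{S_e^0}\cap S_{w_0}^0=\{[1]\}$. Since $S_e^0\cong N(t^{-1}\mathbb C[t^{-1}])$, these are the conditions defining $\mathcal N$. It remains to show that every $n\in\mathcal N$ comes from some $L$.

First let $r=1$. Let $\Gamma$ be the image of $G$ in $\dot G(\mathbb C(z)((t)))$, and let $\mathcal I$ be the Iwahori subgroup for the variable $t$. The group $SL_2(\mathbb C[z])$ is generated by elementary matrices and acts transitively on $\mathbb P^1(\mathbb C(z))$. Hence each minimal parahoric lies in $\mathcal I\Gamma$, and so preserves $\mathcal I\Gamma$ under left multiplication.

These parahorics generate the group, so $\mathcal I\Gamma$ is the whole group. This produces $L$, and a central translation makes $\mu_+=0$.

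Now let $r>1$. By the untwisted case, the Taylor series of $n$ satisfies $\operatorname{val}(nv)>-\infty$, where $v$ is a lowest vector of regular weight for the untwisted algebra. This vector generates an integrable $\mathfrak g$-module of regular lowest weight.

The number $\operatorname{val}(nv_{-\Lambda})$ is nonpositive and additive in $\Lambda$, so it is finite for every $\Lambda_j$. Thus the Taylor series lies in some $\mathcal F^\mu$. Lemma 1 gives an $L$ whose curve has this Taylor series, and therefore equals $[n]$. ∎

Induction along the height filtration gives unique factorizations
$$N(\mathbb F)=N(\mathbb A)N(Q)N(S),\qquad N(R[1/t])=N(R)N(S).$$
Call the middle factor in the first factorization the *principal part*. Write $n_p\in N(Q)$ for the principal part at $p$ of $n\in\mathcal N$.

The map $n\mapsto(n_p)_{p\in\mathbb C^\times}$ is a bijection onto the finitely supported equivariant families. To see this, argue by induction on height. At each step one adds the unique rational function that vanishes at infinity and has prescribed principal parts. Uniqueness gives equivariance. The construction also shows that $n$ depends algebraically on the $n_p$ and on the points $p$, as long as these remain distinct.

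**Proposition 12.** *Let $\mathbf a$ be purely imaginary of type $e$. Then $A^\prec(\mathbf a)$ is irreducible and constructible of dimension $\operatorname{ht}\operatorname{wt}\mathbf a$.*

*At its generic point, the $\dot\alpha_i$-coordinate $\xi_i(z)$ of $n$ and its value $\xi_i(0)$ both have pole order $\lambda_1^i$ in $t$, the largest part of $\lambda^i$.*

*Proof.* **Step 1: local description.** View $Q=\mathbb F/(\mathbb A+R[1/t])$ as an $R$-module. It is the injective hull of the residue field. For $m\ge1$, let
$$Q_m=\{\xi\in Q:\dim R/\operatorname{Ann}\xi=m\}.$$
The possible annihilators $I$ form the nonempty open Gorenstein locus of the punctual Hilbert scheme. That scheme is irreducible of dimension $m-1$ by Briançon's theorem [Br]. For a given $I$, the element $\xi$ ranges over the generators of the $m$-dimensional module $(0:_QI)$. So $Q_m$ is the injective image of an open subset of a rank $m$ vector bundle. It is irreducible of dimension $2m-1$.

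Let $\mathcal N_{i,m}$ be the set of principal parts of the elements $\dot x_i(\xi)k$, with $\xi\in Q_m$ and $k\in N(R)$. We claim:

> $n_p\in\mathcal N_{i,m}$ exactly when $\mathcal Z_{\omega_i}$ has multiplicity $m$ at $p$ and the other $\mathcal Z_{\omega_l}$ miss $p$.

Consider first an element $g_0\in SL_2(R[1/t])\cap SL_2(\mathbb A)\,x(\xi)$. Such an element exists for every $\xi\in Q$, by ind-properness of the affine Grassmannian. We have
$$g_0^{-1}R^2=R[1/t]^2\cap x(-\xi)\mathbb A^2 .$$
The second coordinates of this module form the ideal $\operatorname{Ann}\xi$. By the proof of Lemma 5(2), this is also the ideal of the first column of $g_0$.

Suppose the multiplicities are as stated. Lemma 5(3) gives $\dot g\in\dot G(R)g_0N(R[1/t])$. Multiplying $g_0$ on the right by an element of $x(S)$, we may assume $g_0\in SL_2(\mathbb A)x(\xi)$ with $\xi\in Q$. Then $\xi\in Q_m$ and $n\in N(\mathbb A)\dot x_i(\xi)N(R)N(S)$, so $n_p\in\mathcal N_{i,m}$.

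Conversely, suppose $n_p\in\mathcal N_{i,m}$. Then $\dot g\in\dot G(\mathbb A)g_0N(R[1/t])$. The left factor has entries in $\mathbb A\cap R[1/t]=R$. So the ideals at $p$ are those of $g_0$, which proves the claim.

**Step 2: local dimension.** For fixed $m$, the pole orders in $u$ and $t$ are bounded. So the principal part of $\dot x_i(\xi)k$ is a polynomial function of finitely many coefficients of $\xi$ and $k$. Thus $\mathcal N_{i,m}$ is irreducible and constructible. The $\dot\alpha_i$-coordinate of this principal part is $\xi$.

Fix $\xi$, and let $V$ be the nilradical of the $i$th minimal parabolic subalgebra. Differentiate with respect to $k$ at $k=1$, in a direction $v\in V_R$. The derivative is the middle component of $v$ in
$$V_{\mathbb F}=\operatorname{Ad}(\dot x_i(-\xi))V_{\mathbb A}\oplus V_Q\oplus V_S.$$
It vanishes exactly when $v\in g_0^{-1}V_R+V_S$. By Lemma 5(2) and (5), the rank of this differential is
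$$\ell_V(g_0)=\frac m2\Big(\sum_{\dot\alpha>0}\langle\dot\alpha,\dot\alpha_i^\vee\rangle^2-4\Big)=m(hd_i-2).$$
Adding $\dim Q_m$ gives $\dim\mathcal N_{i,m}\ge mhd_i-1$.

**Step 3: globalization.** Fix a representative $i$ of each orbit of nodes. For each part $m$ of $\lambda^i$, choose a point $p\in\mathbb C^\times$ and an element of $\mathcal N_{i,m}$. Require the points to lie in distinct $\langle\zeta\rangle$-orbits.

These choices form an irreducible parameter space. By Lemma 11 and Step 1, it maps onto $A^\prec(\mathbf a)\subset X(\operatorname{wt}\mathbf a)$ with finite fibres. The map is algebraic, since the Taylor coefficients of $n$ are.

Each part contributes at least $mhd_i=\operatorname{ht}(d_im\,rc)$ to the dimension. So the dimension is at least $\operatorname{ht}\operatorname{wt}\mathbf a$, and Proposition 9 gives equality.

Finally, $\xi_i(z)$ is the sum of the elements $\xi$ attached to the points of $\mathcal Z_{\omega_i}$. Every element of $Q_m$ is killed by $t^m$, and every nonzero multiple of $t^{-m}u^{-1}$ lies in $Q_m$. If $\sigma i=i$, the points of one orbit contribute equally at $z=0$. Thus both pole orders are at most $\lambda_1^i$, with equality generically. ∎

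### 6.3. Proof of part (2) of the Main Theorem

We show that the property "$A^\prec(\mathbf a)$ is irreducible and constructible of dimension $\operatorname{ht}\operatorname{wt}\mathbf a$" is invariant under moves.

If $\beta_1=\alpha_j$, then $y_j(\mathcal K)$ fixes every later vertex of the path and all the $I_{w\omega_i}$. So Lemma 3 restricts to an isomorphism
$$A^\prec(0,a_2,\dots)\times E_a\cong A^\prec(a,a_2,\dots).\tag{10}$$
The same holds at the other end. This treats move 1.

For move 2, suppose $a_1=0$, and let $\prec'$ be the rotated path. Take $M$ large and put $M'=M+\langle\alpha_j,\operatorname{wt}\mathbf a\rangle$. The function $J_j$ is bounded on each $X(\mu)$. By Lemmas 3 and 4, it therefore vanishes identically on both
$$A^\prec(M,a_2,\dots,a^1)\quad\text{and}\quad A^{\prec'}(a_2,\dots,a^1,M').\tag{11}$$
These two strata have the same weight, and on both we get $\varphi_j^*=M$ and $\varphi_j=M'$. By §2.1 and Lemma 2, multiplication by $\tilde s_j$ followed by a translation is an isomorphism between them. Together with (10), this treats move 2.

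Proposition 12 now gives the property for every datum. For a fixed path the strata are disjoint, so their closures are distinct MV cycles.

By Proposition 10, the number of MV cycles in $X(\mu)$ is the number of elements of $B(-\infty)$ of weight $\mu$. This is also the number of Lusztig data of weight $\mu$; see (M1) below. Hence every cycle occurs. ∎

In particular, a generic point of any MV cycle is regular.

## 7. Identification of the polytopes

Let $P_b$ be the affine MV polytope of $b\in B(-\infty)$, with lowest vertex $0$. Its Lusztig datum along a path consists of its edge lengths and the partitions $\pi^{w\omega_i}$.

We use the following known properties [TW, §3; MT2, §3]. The formula for the Saito reflection in (M3) is [MT1, Proposition 2.2].

- **(M1)** For each path, taking the datum of $P_b$ is a weight-preserving bijection from $B(-\infty)$ to the set of Lusztig data.
- **(M2)** If $\alpha_j$ is last, its entry is $\varphi_j(b)$, and $e_j$ changes only that entry. If $\alpha_j$ is first, the same holds for $\varphi_j^*$ and $e_j^*$.
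- **(M3)** If $\alpha_j$ is first and $\varphi_j^*(b)=0$, move 2 takes the datum of $b$ to that of its Saito reflection $f_j^{\max}(e_j^*)^Mb$, for $M\gg0$.
- **(M4)** Suppose that the datum of $b$ of type $e$ is purely imaginary. Let $i$ be a node in the orbit $j$, and let $m$ be the largest part of $\pi^{\omega_i}$, or $0$ if it is empty. Then $\varphi_j^*(b)=m$, we have $\mu_{s_j}^+=m\alpha_j^\vee$, and $\pi^{s_j\omega_i}$ is $\pi^{\omega_i}$ with one largest part removed.

Property (M4) is the rank two trapezoid rule [MT1, Theorem 3.11(I)], applied to the 2-face between the vertical edges of types $e$ and $s_j$. When this face has type $A_2^{(2)}$, its long simple root is $\alpha_j^\vee$.

By §6.3, the cycle $Z_b$ also has a Lusztig datum along each path. These data satisfy (M2), by (10). They satisfy (M3), by (9) and the isomorphism between the strata (11). So moves act compatibly on the data of $Z_b$ and of $P_b$.

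**The real entries agree.** Moves 1 and 2 bring any given real entry to an end of the path. There it equals $\varphi_j^*$ or $\varphi_j$ in both parametrizations. Every positive system lies on a path, so a generic $L\in Z_b$ has $P(L)=P_b$ as an undecorated polytope.

**The partitions agree.** We prove that a generic $L\in Z_b$ has $\lambda_{w\omega_i}(L)=\pi^{w\omega_i}$ for all $i$. We use induction, over all pairs $(b,w)$, on the length of the vertical edge of type $w$.

Moves preserve this length and both tuples of partitions. So we may assume that $w=e$ and that the data are purely imaginary.

Fix a node $i$ in an orbit $j$, and let $m$ be as in (M4). By (3), $\varphi_j^*(L)$ is the pole order of $\xi_i(0)$. Proposition 12 and (M4) show that $\lambda_{\omega_i}$ also has largest part $m$. If $m=0$, both partitions are empty.

Suppose $m>0$. By (M4), the vertical edge of type $s_j$ is shorter than that of type $e$. The induction hypothesis gives
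$$\lambda_{s_j\omega_i}=\pi^{s_j\omega_i},\qquad\lambda_{\omega_l}=\pi^{\omega_l}\quad(l\notin j).$$
Formula (7) for type $e$ then gives $|\lambda_{\omega_i}|=|\pi^{\omega_i}|$.

Next, $\nu_{s_j}-\nu_e=m\alpha_j^\vee$ by (M4) and Proposition 7. In $\dot W$, the element $s_j$ is the longest element for the nodes of $j$. Take a reduced word for it beginning with $i$. We claim that all the successive edges between the points $\nu_w$ along this word have length $m$.

- If the nodes of $j$ are pairwise orthogonal, this follows from $\alpha_j^\vee=\sum_{l\in j}\dot\alpha_l^\vee$.
- Otherwise $j=\{i,i'\}$ has type $A_2$, and $\alpha_j^\vee=2(\dot\alpha_i^\vee+\dot\alpha_{i'}^\vee)$. The three lengths satisfy $m_1+m_2=m_2+m_3=2m$. Also $m_1=\operatorname{pol}\xi_i(z)=m$ by Proposition 12. So all three equal $m$.

The point $L$ is regular at both $e$ and $s_j$. Parts (2) and (3) of Lemma 6 therefore give
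$$\sum_{l\in j}\mathcal Z_{s_j\omega_l}\equiv\sum_{l\in j}\mathcal Z_{\omega_l}\pmod m .$$
All multiplicities on both sides lie between $0$ and $m$. Hence $\lambda_{\omega_i}$ and $\lambda_{s_j\omega_i}$ have the same parts smaller than $m$. By (M4), these are also the parts of $\pi^{\omega_i}$ smaller than $m$. All remaining parts of $\lambda_{\omega_i}$ and $\pi^{\omega_i}$ equal $m$, and the two partitions have the same size. So $\lambda_{\omega_i}=\pi^{\omega_i}$, completing the induction.

**Proof of parts (1) and (3).** The stratum $A(P_b)$ lies in a Lusztig stratum whose closure is $Z_b$. By semicontinuity of the $D_\gamma$, every $L\in Z_b$ has $P(L)\subset P_b$.

Choose finitely many paths that include every type and together pass through every vertex of $P_b$. The intersection of the corresponding Lusztig strata contains a dense open subset of $Z_b$, and it lies in $A(P_b)$. Hence $\overline{A(P_b)}=Z_b$.

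Conversely, suppose that $\overline{A(P)}=Z_b$. Then $A(P)$ meets this open subset. So $P$ and $P_b$ have the same partitions and the same vertex for every positive system. The union of the Tits cone and its negative is dense, so these are all the vertices, and $P=P_b$. This proves (1).

Part (3) follows from Propositions 10 and 7. ∎

## References

- [At] M. Atiyah, *Instantons in two and four dimensions*, Comm. Math. Phys. 93 (1984).
- [BDKT] P. Baumann, T. Dunlap, J. Kamnitzer, P. Tingley, *Rank 2 affine MV polytopes*, arXiv:1202.6416.
- [BaG] P. Baumann, S. Gaussent, *On Mirković–Vilonen cycles and crystal combinatorics*, arXiv:math/0606711.
- [BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).
- [BV] A. Bouthier, E. Vasserot, *On the geometric Satake equivalence for Kac–Moody groups*, arXiv:2510.11466.
- [BoG] T. Bozec, S. Gaussent, *MV polytopes and masures*, arXiv:2110.14964.
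- [BFG] A. Braverman, M. Finkelberg, D. Gaitsgory, *Uhlenbeck spaces via affine Lie algebras*, arXiv:math/0301176.
- [BFK] A. Braverman, M. Finkelberg, D. Kazhdan, *Affine Gindikin–Karpelevich formula via Uhlenbeck spaces*, Springer Proc. Math. 9 (2012).
- [Br] J. Briançon, *Description de $\mathrm{Hilb}^n\,\mathbb C\{x,y\}$*, Invent. Math. 41 (1977).
- [HSW] J. Hong, L. Shen, D. Weng, *Combinatorics of Mirković–Vilonen cycles in twisted affine Grassmannians*, arXiv:2610.04730.
- [Kac] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.
- [Kam] J. Kamnitzer, *Mirković–Vilonen cycles and polytopes*, Ann. of Math. 171 (2010).
- [KS] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997).
- [Mu] D. Muthiah, *Double MV cycles and the Naito–Sagaki–Saito crystal*, arXiv:1108.5404.
- [MT1] D. Muthiah, P. Tingley, *Affine PBW bases and MV polytopes in rank 2*, arXiv:1209.2205.
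- [MT2] D. Muthiah, P. Tingley, *Affine PBW bases and affine MV polytopes*, arXiv:1609.06613.
- [Na] H. Nakajima, *Lectures on Hilbert Schemes of Points on Surfaces*, AMS, 1999.
- [TW] P. Tingley, B. Webster, *Mirković–Vilonen polytopes and Khovanov–Lauda–Rouquier algebras*, arXiv:1210.6921.
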